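# Tight Entropy Bounds for Privacy Amplification

Claude

*Autonomous unpublished manuscript*

## Abstract

A privacy amplification protocol lets two parties who share an $n$-bit secret of min-entropy $k$ agree on an $m$-bit key, with error $\varepsilon$, over a channel controlled by an unbounded adversary. The best known protocol, due to Li (FOCS 2023), has two rounds and entropy loss $k-m=O(\log(1/\varepsilon)+\log\log n)$.

We settle the role of both terms. Every two-round protocol with $k\le n/3$ must have $k\ge\log\log n+2\log(1/\varepsilon)-\log\log(1/\varepsilon)-O(1)$. Every protocol with $k\le n-2$, in any number of rounds, loses $3\log(1/\varepsilon)-O(1)$ bits. Conversely, we give explicit protocols that lose only $3\log(1/\varepsilon)+O(1)$ bits. They take two rounds when $k\ge C(\log(1/\varepsilon)+\log\log n)$, and three rounds as soon as $k\ge C\log(1/\varepsilon)$, however large $n$ is.

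The two-round lower bound builds on the method by which Gur and Shinkar derived codes from non-malleable extractors. We show that every two-round protocol induces a code of low weight whose words can serve as seeds for the key.

## 1 Introduction

Privacy amplification [BBR88] is a basic task in information-theoretic cryptography. Alice and Bob hold a common secret that is partly known to an adversary, Eve, and they wish to distill from it a key about which she knows almost nothing. If Eve only listens, it suffices to send the seed of a strong extractor. The task is much harder if Eve is *active* and may rewrite, drop and reorder messages.

In more detail, the secret $X\in\{0,1\}^n$ has min-entropy $k$ given Eve's information, and each party either rejects or outputs an $m$-bit key. A protocol has error $\varepsilon$ if the parties output different keys with probability at most $\varepsilon$, and each key is $\varepsilon$-close to uniform given Eve's view. The main costs are the number of *rounds* (messages), the entropy $k$ needed for the protocol to run at all, and the *entropy loss* $k-m$.

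For a passive adversary these costs are understood up to additive constants. One round suffices, and the optimal loss is $2\log(1/\varepsilon)\pm O(1)$, with no dependence on $n$ [RT00].

For an active adversary, one round is possible only if $k>n/2$ [MW97, DKKRS12, DW09]. Renner and Wolf [RW03] gave the first protocol for lower entropy, and Chandran et al. [CKOR10] reduced the loss to $O(\log(n/\varepsilon))$ using many rounds. Dodis and Wichs [DW09] introduced non-malleable extractors and showed that they yield two-round protocols. A long sequence of constructions, beginning with [DLWZ14], led to Li's explicit two-round protocol [Li23], whose entropy requirement and loss are $O(\log(1/\varepsilon)+\log\log n)$.

Li observes that the term $\log\log n$ is unavoidable within the Dodis–Wichs protocol, because of the length of its authentication key. Gur and Shinkar [GS18] proved that non-malleable extractors themselves need entropy $\Omega(\log\log n)$. Both statements concern one way of building a protocol. For arbitrary protocols of two or more rounds, we know of no earlier lower bound on the entropy or the loss that grows with $n$, and of none that exceeds the passive bound.

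> **Question:** How much entropy does an active adversary cost? In particular, must the cost grow with $n$?

We answer this question by determining the entropy loss up to an additive constant, and the entropy requirement of two or more rounds up to a constant factor.

### 1.1 Our results

Our first result shows that $\log\log n$ bits of entropy are needed by every two-round protocol, regardless of its design, its communication and its running time.

**Theorem 1 (Two rounds).** *Let $\varepsilon\le 1/400$ and $n\ge 2k+9$. Every two-round protocol with error $\varepsilon$, even one with a one-bit key, satisfies*
$$k\ \ge\ \log\log(n-2k-7)+2\log(1/\varepsilon)-\log\log(1/\varepsilon)-22 .$$

Next, we show that an active adversary forces a larger loss than a passive one, and that interaction cannot recover the difference.

**Theorem 2 (Entropy loss).** *Let $\varepsilon\le 1/64$ and $k\le n-2$. Every protocol with error $\varepsilon$, in any number of rounds, satisfies $k-m\ge 3\log(1/\varepsilon)-16$.*

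Finally, we match both bounds with explicit protocols.

**Theorem 3 (Optimal protocols).** *There is an absolute constant $C$ such that, for $\varepsilon\le1/2$ and $k\le n$, a polynomial-time protocol with error $\varepsilon$, communication $O(k+\log n)$ and entropy loss $3\lceil\log(1/\varepsilon)\rceil+15$ exists*

1. *in two rounds, if $k\ge C(\log(1/\varepsilon)+\log\log n)$;*
2. *in three rounds, if $k\ge C\log(1/\varepsilon)$.*

For $k\le n/3$, where one round is impossible, the picture is therefore as follows.

| Rounds | Entropy required | Entropy loss |
|---|---|---|
| 2, previous best [Li23] | $O(\log(1/\varepsilon)+\log\log n)$ | $O(\log(1/\varepsilon)+\log\log n)$ |
| 2 | $\Theta(\log(1/\varepsilon)+\log\log n)$ | $3\log(1/\varepsilon)\pm O(1)$ |
| 3 or more | $\Theta(\log(1/\varepsilon))$ | $3\log(1/\varepsilon)\pm O(1)$ |

Thus $\log\log n$ bits must be present for two rounds to work, but they need not be lost, and a third round removes the requirement.

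We use the standard definition of [DLWZ14], with perfect correctness and pre-application robustness. The lower bounds also hold under the stronger post-application notion (see [ADJMR14]), but we do not claim that notion for our protocols. Our communication exceeds the $O(\log(n/\varepsilon))$ bits of [Li23] when $k$ is large.

### 1.2 Technical overview

Write $K=2^k$. The argument of [GS18] restricts a non-malleable extractor to a source of $K$ points and assigns each seed its *evaluation vector* on these points. An adversary can substitute one seed for another with a similar vector, so most of the vectors must form a code. As there are at least about $n$ seeds, a bound on the size of codes gives $K\gtrsim\log n$.

This does not apply directly to protocols. Their messages may depend on the secret, and replacing a message by an equivalent one may do no harm, since the parties may still agree. We proceed in two steps.

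1. Show that an evaluation vector of Bob's reply, together with the secret, determines the key.
2. Show that these vectors are too few to serve as seeds, unless $K$ is large.

**Deriving codes from protocols.** Let the secret be uniform in a random set of about $K$ points. Fix Alice's message, and evaluate Bob's reply on an $O(\varepsilon)$ fraction of the points, recording which points are consistent with it. The resulting vector has length $O(\varepsilon K)$. Its weight is $O(\varepsilon^2K)$, since otherwise Eve could pose as Bob.

Eve can replace the reply by a canonical one that is consistent with all the marked points. If the secret is among them, Alice accepts. This happens with probability well above $\varepsilon$, so the replacement must usually preserve the key. Hence the key is essentially a function of the secret and the vector.

**Counting the codewords.** There are $2^{O(\varepsilon^2\log(1/\varepsilon)K)}$ vectors of this length and weight. If this number is much smaller than $n$, Eve's side information can list the key for every vector and still leave $k$ bits of entropy. This is the seed-length argument of Nisan and Zuckerman [NZ96], and it gives Theorem 1.

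**The third $\log(1/\varepsilon)$.** To prevent impersonation, a transcript must typically reveal $\log(1/\varepsilon)-O(1)$ bits about the secret. This is an interactive, two-sided form of the classical bounds for authentication [Sim84, Mau00]. What remains is a random set of about $\varepsilon K$ points. As in [RT00], the key deviates from uniform on such a set by about $\sqrt{2^m/(\varepsilon K)}$. Comparing this with $\varepsilon$ gives Theorem 2.

**Matching protocols.** The Dodis–Wichs protocol authenticates an extractor seed $W$. Its tag depends on $W$, so the usual analysis gives up the whole authentication key. We extract with a function linear in $W$ and authenticate with a function linear in $W^3$. The two are nearly uncorrelated, and only the length of the tag is lost. Paying once for a tag and twice for extraction also occurs in the one-round protocol of [DKKRS12], which loses a further $n-k$ bits.

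With three rounds, the parties first hash the secret to $k$ bits using a seed that is never authenticated. They then compare the two hash values using a two-source non-malleable extractor, as Aggarwal et al. [AORSS22] do for tampered memories. Eve could pass this comparison by making Bob's hash value predictable. To stop her, Alice adds to her tag the answer to a fresh challenge in the style of [RW03]. Alice's non-malleable output hides this answer, so Eve cannot reuse it.

### 1.3 Organization

Section 2 contains definitions and the results we cite. Section 3 proves two extraction lemmas, which are used only in the protocols. Sections 4, 5 and 6 prove Theorems 1, 2 and 3, respectively.

## 2 Preliminaries

### 2.1 Notation

Logarithms are in base 2, $U_j$ is uniform on $\{0,1\}^j$, and $[z]_j$ denotes the first $j$ bits of $z$. All random variables take finitely many values. We write $\Delta$ for total variation distance. The average conditional min-entropy is
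$$\tilde H_\infty(X\mid E)=-\log\sum_e\max_x\Pr[X=x,E=e].$$
Conditioning on a further variable with $2^j$ values lowers it by at most $j$. Also, $H_\infty(X\mid E=e)\ge\tilde H_\infty(X\mid E)-j$ except with probability $2^{-j}$ over $e$ [DORS08]. We write $\mathsf{Col}(A\mid V)=\mathbb E_v\sum_a\Pr[A=a\mid V=v]^2$.

For $R\in\{0,1\}^m\cup\{\bot\}$, let $\mathsf{purify}(R)$ be $\bot$ if $R=\bot$, and a fresh uniform string otherwise. Put
$$\mathsf{bias}(R\mid V)=\Delta\big((R,V),(\mathsf{purify}(R),V)\big).$$
Changing $R$ on an event of probability $\delta$ changes this quantity by at most $2\delta$.

### 2.2 Privacy amplification

Alice and Bob receive $X\in\{0,1\}^n$ and have private coins. They send messages in turn, starting with Alice, and output $R_A,R_B\in\{0,1\}^m\cup\{\bot\}$, where $m\ge1$. A party *accepts* if its output is not $\bot$. Eve holds side information $E$ and controls the content and timing of all deliveries. Her *view* consists of $E$, her coins and the messages.

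**Definition 2.1 ([DLWZ14]).** A protocol for min-entropy $k$ has error $\varepsilon$ if the following hold whenever $\tilde H_\infty(X\mid E)\ge k$.

- *Correctness.* If Eve is passive, then $R_A=R_B\ne\bot$ with probability 1.
- *Robustness.* For every Eve, both parties accept and $R_A\neq R_B$ with probability at most $\varepsilon$.
- *Extraction.* For every Eve, $\mathsf{bias}(R_A\mid\text{view})\le\varepsilon$ and $\mathsf{bias}(R_B\mid\text{view})\le\varepsilon$.

Let $P(\tau\mid x)$ be the probability of the transcript $\tau$ in a passive run on $x$. The pairs of coins that produce $\tau$ form a product set. So if $P(\tau\mid x)>0$, correctness gives a key $r(x,\tau)\neq\bot$ that is output by *any* party with input $x$ whose own transcript is $\tau$. We define $r$ arbitrarily elsewhere.

**Random sources.** Let $N=2^n$, $K=2^k$ and $p=K/N$. A *$p$-random set* contains each point of $\{0,1\}^n$ independently with probability $p$, and we denote its law by $\mathcal B_p$. Let $X$ be uniform and let $S=S_0\cup\{X\}$, where $S_0$ is an independent $p$-random set. Then
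$$\Pr[X=x,\ S=s]=\mathbf 1_{x\in s}\cdot\mathcal B_p(s)/K. \tag{1}$$
In particular $\tilde H_\infty(X\mid S)\ge k$, so Eve may be given $S$.

### 2.3 Hashing and extractors

For integers $d$ and $j\le q$, there is an explicit family of linear maps $\{0,1\}^d\to\{0,1\}^j$, with $2q$-bit keys, that sends any given $z\ne0$ to any given value with probability at most $2^{-j}+d2^{-q}$. To obtain it, read $z$ as a polynomial, evaluate it at a random point of $\mathsf{GF}(2^q)$, multiply by a random element, and keep $j$ bits. The fields can be constructed in polynomial time [Sho90]. We use two instances.

- The *short hash* $h_\kappa$ has $j=t$ and $q=t+\lceil\log d\rceil$, for a parameter $t$. The probability above is at most $2^{1-t}$.
- The *source hash* $H_y$ has $d=n$, $j=k$ and $q=k+\lceil\log n\rceil$. Two distinct inputs agree on the first $i$ output bits with probability at most $2^{-i}+2^{-k}$.

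If $\tilde H_\infty(X\mid V)\ge k'$, where $k'\le k$, and $Y$ is a uniform independent key, then the leftover hash lemma (see [DORS08]) gives
$$\mathsf{bias}\big([H_Y(X)]_i\mid V,Y\big)\le 2^{(i-k')/2}. \tag{2}$$
If $k'=k$, then also
$$\mathsf{Col}\big(H_Y(X)\mid V,Y\big)\le 3\cdot2^{-k}. \tag{3}$$

A function $\mathsf{nmExt}$ is a *$(k,\eta)$-non-malleable extractor* [DW09] if the following holds for every $X$ of min-entropy $k$, an independent uniform seed $Y$, and every $f$ without fixed points. Replacing the first entry of $(\mathsf{nmExt}(X,Y),\mathsf{nmExt}(X,f(Y)),Y)$ by a fresh uniform string changes the distribution by at most $\eta$.

A function $G$ is a *two-source $(k,\eta)$-non-malleable extractor* [CG14] if the same is true of $(G(X_1,X_2),G(f_1(X_1),f_2(X_2)))$ whenever $X_1,X_2$ are independent sources of min-entropy $k$ and at least one of $f_1,f_2$ has no fixed points. Truncating the output preserves both properties.

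**Theorem 2.2 ([Li23]).** *There are constants $C_0,\beta>0$ for which the following hold.*

1. *If $d_0=C_0\log(n/\eta)$ and $k\ge C_0\log(d_0/\eta)$, there is an explicit $(k,\eta)$-non-malleable extractor for $n$-bit sources with seed length $d_0$ and output length $\lfloor k/4\rfloor$.*
2. *For all large $\ell$, there is an explicit two-source $((1-\beta)\ell,2^{-\beta\ell})$-non-malleable extractor for two $\ell$-bit sources with output length $\lfloor\beta\ell\rfloor$.*

## 3 Refined extraction bounds

The protocols need a key that stays uniform in the presence of a tag computed from its own seed. They also need non-malleability in the presence of a short leakage. We treat these in turn.

Let $\mathbb F=\mathsf{GF}(2^{2k+3})$, identified linearly with $\{0,1\}^{2k+3}$, and embed $\{0,1\}^k$ by padding with zeros. The degree is odd, so $w\mapsto w^3$ is a bijection. Weil's bound [LN97, Theorem 5.38] gives, for $\gamma\neq0$ and any $\gamma'$,
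$$\Big|\mathbb E_{w\in\mathbb F}(-1)^{\mathrm{Tr}(\gamma w+\gamma'w^3)}\Big|\le 2|\mathbb F|^{-1/2}\le 2^{-k}. \tag{4}$$

In the next lemma, the event $\{\Lambda=\sigma\}$ models a party's decision to accept, which Eve may try to correlate with the key.

**Lemma 3.1.** *Let $V,A,\Psi,\Lambda$ be jointly distributed, where $A\in\{0,1\}^k$ satisfies $\mathsf{Col}(A\mid V)\le3\cdot2^{-k}$ and $\Psi:\mathbb F\to\{0,1\}^t$ is a $\mathsf{GF}(2)$-affine map. Let $W\in\mathbb F$ be uniform and independent of them, and put $R=[WA]_m$ and $T=\Psi(W^3)$. For any function $\sigma$, let $R^*=R$ if $\Lambda=\sigma(V,W,T)$, and $R^*=\bot$ otherwise. Then*
$$\mathsf{bias}(R^*\mid V,W,T)\le 2^{(m+t-k)/2}.$$

*Proof.* For fixed $v,w$, let $\pi(\rho,\tau,l)$ be the conditional probability that $(R,T,\Lambda)=(\rho,\tau,l)$, and let $\bar\pi(\tau,l)$ be its average over $\rho$. The bias equals
$$\tfrac12\,\mathbb E_{v,w}\sum_{\rho,\tau}\big|\pi(\rho,\tau,\sigma(v,w,\tau))-\bar\pi(\tau,\sigma(v,w,\tau))\big|.$$
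By Cauchy–Schwarz this is at most $\frac12\sqrt{2^{m+t}\Sigma}$, where
$$\Sigma=\mathbb E_{v,w}\sum_{\rho,\tau,l}\big(\pi(\rho,\tau,l)-\bar\pi(\tau,l)\big)^2=\mathbb E\Big[\mathbf 1_{\Lambda=\tilde\Lambda}\,\mathbf 1_{T=\tilde T}\,\big(\mathbf 1_{R=\tilde R}-2^{-m}\big)\Big].$$
Here $(\tilde A,\tilde\Psi,\tilde\Lambda)$ is a second copy, independent given $V$, and both copies use the same $W$.

The case $A=\tilde A$ contributes at most $3\cdot2^{-k}$. Otherwise, fix both copies and expand in characters:
$$\mathbf 1_{T=\tilde T}\big(\mathbf 1_{R=\tilde R}-2^{-m}\big)=2^{-m-t}\sum_{\alpha\ne0}\sum_{\alpha'}(-1)^{\langle\alpha,[W(A+\tilde A)]_m\rangle+\langle\alpha',(\Psi+\tilde\Psi)(W^3)\rangle}.$$
The first inner product is a nonzero linear function of $W$, and the second is an affine function of $W^3$. By (4), each summand has mean at most $2^{-k}$ in absolute value. Hence $\Sigma\le4\cdot2^{-k}$. ∎

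**Lemma 3.2.** *Let $G$ be the extractor of Theorem 2.2(2), truncated to $\mu\le\beta\ell$ bits. Let $A,A'\in\{0,1\}^\ell$ and $L\in\{0,1\}^\lambda$ be jointly distributed, with $A$ uniform. Let $U\in\{0,1\}^\ell$ be uniform and independent of them, and let $U'=g(U)$. Then for every predicate $\Phi$, the probability of the event*
$$(A',U')\ne(A,U)\quad\text{and}\quad\Phi\big(G(A,U),G(A',U'),L,U\big)$$
*changes by at most $2^{2\mu+\lambda+1-\beta\ell}$ when the first argument of $\Phi$ is replaced by a fresh uniform string.*

*Proof.* We can write $(A',L)$ as a function of $A$ and independent coins, and by averaging we may fix the coins. The change in probability is the sum, over the $2^{2\mu+\lambda}$ triples $(z,z',l)$, of
$$\mathbb E\Big[\mathbf 1_{(A',U')\ne(A,U)}\,\mathbf 1_{L=l}\,\mathbf 1_{\Phi(z,z',l,U)}\cdot\mathbf 1_{G(A',U')=z'}\big(\mathbf 1_{G(A,U)=z}-2^{-\mu}\big)\Big].$$
The first three indicators restrict $(A,U)$ to a disjoint union of two rectangles. On one of them $A'\ne A$, and on the other $A'=A$ and $U'\neq U$.

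A rectangle of measure below $2^{-\beta\ell}$ contributes at most $2^{-\beta\ell}$ in absolute value. On a larger rectangle, $A$ and $U$ are independent sources of min-entropy at least $(1-\beta)\ell$. One of the two tampering functions has no fixed point on its side of the rectangle, and we may redefine it elsewhere so that it has none at all. By non-malleability, the contribution is again at most $2^{-\beta\ell}$. ∎

## 4 Proof of Theorem 1

Fix a two-round protocol with error $\varepsilon\le1/400$, and assume $n\ge2k+9$. Keeping only the first bit of each key preserves Definition 2.1, so assume $m=1$.

Throughout this section $X$ is uniform, $(Y,W)$ is the transcript of a passive run, and $R=r(X,Y,W)$. Let $\alpha(y\mid x)$ be the probability that Alice sends $y$ on input $x$, and let $\alpha(y)$ be its average over $x$.

### 4.1 The first message

Alice's message may depend on the secret, so we first limit what it reveals. Say that $x$ is *typical for $y$* if
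$$\alpha(y)/100\ \le\ \alpha(y\mid x)\ \le\ 100K\alpha(y).$$

**Claim 4.1.** *$X$ is typical for $Y$ with probability at least $0.97-2\varepsilon$.*

*Proof.* The lower inequality fails with probability at most $\sum_y\alpha(y)/100=0.01$.

Say that $y$ *exposes* $x$ if the upper inequality fails, and let $\theta$ be the probability that $Y$ exposes $X$. Each $y$ exposes at most $N/(100K)$ points. Hence the event $F$ that $Y$ exposes a point of $S_0$ has probability at most $0.01$.

Consider a passive Eve who holds $S=S_0\cup\{X\}$. If $Y$ exposes some $x\in S$, she guesses that the key is $r(x,Y,W)$, and otherwise she tosses a coin. Outside $F$, she is right whenever $X$ is exposed, and is right with probability $1/2$ otherwise. Her success probability is thus at least $\frac12(0.99)+\frac12(\theta-0.01)$. By extraction it is at most $\frac12+\varepsilon$, so $\theta\le0.02+2\varepsilon$. ∎

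The next claim says that Bob's key withstands a long leakage, even one that depends on Alice's message.

**Claim 4.2.** *Let $\Omega$ be independent of $(X,W)$ given $Y$. Let $\Lambda\in\{0,1\}^b\cup\{\bot\}$ be a function of $(X,Y,\Omega)$ that equals $\bot$ whenever $X$ is not typical for $Y$. If $b\le n-2k-7$, then every Boolean function $g$ satisfies*
$$\Pr\big[\Lambda\ne\bot\text{ and }g(Y,\Omega,\Lambda,W)=R\big]\le\tfrac12\Pr[\Lambda\neq\bot]+\varepsilon .$$

*Proof.* Define side information by $E=(Y,\Omega,\Lambda)$ if $\Lambda\ne\bot$, and $E=\bot$ otherwise. By typicality,
$$\sum_e\max_x\Pr[X=x,E=e]\ \le\ \frac1N+2^b\sum_{y,\omega}\frac{100K\alpha(y)}N\Pr[\Omega=\omega\mid Y=y]\ \le\ 2^{7+b+k-n}\ \le\ 2^{-k}.$$
So $E$ is admissible. If $E\ne\bot$, Eve ignores Alice and sends Bob the message $Y$ contained in $E$. Bob accepts, and his reply and key are distributed as $W$ and $R$, jointly with $(X,E)$. The claim follows by applying extraction to the test that $E\neq\bot$ and Bob's key equals $g$. ∎

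### 4.2 From the protocol to a code

For a transcript $(y,w)$, let
$$A_{y,w}=\{x:\ x\text{ is typical for }y\text{ and }P(y,w\mid x)>0\}.$$
If Alice holds $x\in A_{y,w}$, sends $y$ and receives $w$, then she outputs $r(x,y,w)$.

Let $\delta=100\varepsilon$, and let $D$ be a $\delta p$-random set independent of the run. The *evaluation vector* of $(y,w)$ is $v_{y,w}=D\cap A_{y,w}$, viewed as a word in $\{0,1\}^D$. Put
$$B=10^4\varepsilon K\qquad\text{and}\qquad j=400\varepsilon B=4\cdot10^6\varepsilon^2K .$$

**Lemma 4.3.** *There are functions $\varphi_{y,v}:\{0,1\}^n\to\{0,1\}$, indexed by messages $y$ and sets $v\subseteq\{0,1\}^n$, such that with probability at least $0.94-2\varepsilon$ all of the following hold: $X$ is typical for $Y$, $|D|\le B$, $|v_{Y,W}|\le j$, and $R=\varphi_{Y,v_{Y,W}}(X)$.*

*Proof.* We bound the weight by one attack and obtain the functions from another.

**Claim 4.4.** $\mathbb E|A_{Y,W}|\le400\varepsilon N$.

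*Proof.* Let $\tilde W$ be a fresh sample from the law of $W$ given $Y$, and let $\theta=\Pr[X\in A_{Y,\tilde W}]$. Eve, with no side information, can forward $Y$ to Bob and deliver $\tilde W$ to Alice. By robustness,
$$\Pr[X\in A_{Y,\tilde W}\text{ and }r(X,Y,\tilde W)\ne R]\le\varepsilon .$$
Now apply Claim 4.2 with $\Omega=\tilde W$, taking $\Lambda=r(X,Y,\tilde W)$ if $X\in A_{Y,\tilde W}$ and $\Lambda=\bot$ otherwise. This gives
$$\Pr[X\in A_{Y,\tilde W}\text{ and }r(X,Y,\tilde W)=R]\le\theta/2+\varepsilon .$$
Adding the two bounds yields $\theta\le4\varepsilon$. On the other hand, given $Y=y$, each typical point has probability at least $1/(100N)$. Hence $\theta\ge\mathbb E|A_{Y,\tilde W}|/(100N)$. Finally, $(Y,\tilde W)$ has the same law as $(Y,W)$. ∎

For a set $J$, let $w^*(y,J)$ be the lexicographically first $w$ with $J\subseteq A_{y,w}$, or a default message if there is none. Define
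$$\varphi_{y,v}(x)=r\big(x,\,y,\,w^*(y,v\cup\{x\})\big).$$

**Claim 4.5.** *The probability that $X$ is typical for $Y$ and $\varphi_{Y,v_{Y,W}}(X)\ne R$ is at most $0.01$.*

*Proof.* Eve holds $S=S_0\cup\{X\}$ and draws a $\delta$-random set $I$. She forwards $Y$, receives $W$, and delivers $w^*(Y,J)$ to Alice, where $J=S\cap I\cap A_{Y,W}$. Since $J\subseteq A_{Y,W}$, we have $J\subseteq A_{Y,w^*(Y,J)}$.

The event $X\in I$ has probability $\delta$ and is independent of $(X,Y,W)$. Conditioned on it, $S\cap I$ is distributed as $D\cup\{X\}$, jointly with the run. If moreover $X$ is typical for $Y$, then $X\in A_{Y,W}$, and so $J=v_{Y,W}\cup\{X\}$. In this case Alice outputs $\varphi_{Y,v_{Y,W}}(X)$, while Bob outputs $R$. By robustness, the probability in the claim is at most $\varepsilon/\delta=0.01$. ∎

We have $\mathbb E|D|=\delta K=B/100$. By Claim 4.4, $\mathbb E|v_{Y,W}|\le\delta p\cdot400\varepsilon N=j/100$. Lemma 4.3 now follows from Markov's inequality and Claims 4.1 and 4.5. ∎

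*Proof of Theorem 1.* Let $b$ be the number of words of length $\lfloor B\rfloor$ and weight at most $j$. Since $j\le B$, we have $b\,(j/B)^j\le(1+j/B)^B\le e^j$. Therefore
$$b\le(eB/j)^j\le(1/\varepsilon)^j .$$

Suppose that $b\le n-2k-7$, and take $\Omega=D$. If $X$ is typical for $Y$ and $|D|\le B$, let $\Lambda$ list the bits $\varphi_{Y,v}(X)$ for all $v\subseteq D$ with $|v|\le j$, padded to length $b$. Otherwise let $\Lambda=\bot$. Let $g$ compute $v_{Y,W}$ from $(Y,D,W)$ and return the corresponding entry of $\Lambda$, if there is one.

By Lemma 4.3, with probability at least $0.94-2\varepsilon>\frac12+\varepsilon$ we have $\Lambda\neq\bot$ and $g=R$. This contradicts Claim 4.2. Hence
$$\log(n-2k-7)\le j\log(1/\varepsilon)\le2^{22}\varepsilon^2\log(1/\varepsilon)\,K,$$
and taking logarithms proves the theorem. ∎

## 5 Proof of Theorem 2

Fix a protocol with any number of rounds, with $\varepsilon\le1/64$ and $k\le n-2$, and put $M=2^m$. Let $X$ be uniform, let $\tau$ be the transcript of a passive run, and let $R=r(X,\tau)$. Write $P(\tau)$ for the average of $P(\tau\mid x)$ over $x$, and put
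$$Q(x,\tau)=P(\tau\mid x)/P(\tau).$$
Thus $\Pr[X=x\mid\tau]=Q(x,\tau)/N$. We first show that the transcript must reveal information about $X$.

**Lemma 5.1.** $\Pr[Q(X,\tau)>1/(64\varepsilon)]\ge3/4$.

*Proof.* Factor $P(\tau\mid x)=a(\tau\mid x)\,b(\tau\mid x)$, where $a$ and $b$ are the probabilities that Alice's and Bob's coins are consistent with $\tau$. Similarly, write $P(\tau)=\bar a(\tau)\bar b(\tau)$, where $\bar a$ and $\bar b$ are the products of the conditional probabilities $P(\tau_i\mid\tau_{<i})$ over Alice's and Bob's turns, respectively.

Eve runs two separate sessions, one with each party. In each she plays the absent party by sampling from $P(\tau_i\mid\tau_{<i})$, and acts arbitrarily if this is undefined. Given $X=x$, the sessions are independent, and a party accepts whenever its transcript satisfies $P(\tau\mid x)>0$. Summing over such transcripts and using Cauchy–Schwarz, both parties accept with probability at least
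$$\Big(\sum_\tau a\bar b\Big)\Big(\sum_\tau\bar ab\Big)\ge\Big(\sum_\tau\sqrt{P(\tau\mid x)P(\tau)}\Big)^2=\mathbb E\big[Q^{-1/2}\mid X=x\big]^2 .$$
By convexity, the overall probability $\theta$ that both accept is at least $\mathbb E[Q^{-1/2}]^2$.

By robustness, both accept with different first key bits with probability at most $\varepsilon$. To bound the probability of equal first bits, let $E\in\{0,1,\bot\}$ be the first bit of Bob's output, or $\bot$, in a simulation of the session with Bob on input $X$. Then $\tilde H_\infty(X\mid E)\ge n-\log3\ge k$.

An adversary who holds $E$ and runs only the session with Alice produces the same joint law of $(E,R_A)$ as in the attack above. By extraction, both accept with equal first bits with probability at most $\theta/2+\varepsilon$.

It follows that $\theta\le4\varepsilon$, and so $\mathbb E[Q^{-1/2}]\le2\sqrt\varepsilon$. Markov's inequality gives $\Pr[Q^{-1/2}\ge8\sqrt\varepsilon]\le1/4$. ∎

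We also need a lower bound on the fluctuation of a weighted random set.

**Claim 5.2.** *Let $\Xi=\sum_{x\in\mathcal H}q_x\xi_x$, where $q_x>0$ and the $\xi_x$ are independent bits of mean $p\le1/2$. For every real $c$,*
$$\mathbb E|\Xi-c|\ge\frac{\mathbb E\,\Xi}{2\sqrt2\,\sqrt{1+p|\mathcal H|}} .$$

*Proof.* For an independent copy $\Xi'$ we have $2\,\mathbb E|\Xi-c|\ge\mathbb E|\Xi-\Xi'|$. The difference $\Xi-\Xi'$ includes each $q_x$ independently with probability $2p(1-p)\ge p$, with a uniform sign. Khintchine's inequality with its optimal constant [Sza76] states that $\mathbb E|\sum\pm c_i|\ge(\frac12\sum c_i^2)^{1/2}$. Together with Cauchy–Schwarz, and reading $0/0$ as $0$, it gives
$$\sqrt2\,\mathbb E|\Xi-\Xi'|\ \ge\ \mathbb E\Big(\sum_x q_x^2\xi_x\Big)^{1/2}\ \ge\ \mathbb E\,\frac{\sum_x q_x\xi_x}{(\sum_x\xi_x)^{1/2}}\ =\ \sum_xpq_x\,\mathbb E\Big(1+\sum_{x'\ne x}\xi_{x'}\Big)^{-1/2}.$$
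By Jensen's inequality, each of the last expectations is at least $(1+p|\mathcal H|)^{-1/2}$. ∎

*Proof of Theorem 2.* Call a pair $(\tau,\rho)$ *light* if $\Pr[R=\rho\mid\tau]\le2/M$. For any other pair, this probability exceeds $1/M$ by at least half of its value. So extraction, with no side information, shows that $(\tau,R)$ is light with probability at least $1-2\varepsilon$.

Now give a passive Eve the set $S$. For a set $s$, let $Z_\rho$ be the sum of $Q(x,\tau)$ over all $x\in s$ with $r(x,\tau)=\rho$, and let $Z=\sum_\rho Z_\rho$. By (1), the triple $(S,\tau,R)$ takes the value $(s,\tau,\rho)$ with probability $\mathcal B_p(s)P(\tau)Z_\rho/K$. Hence extraction gives
$$\varepsilon\ \ge\ \frac1{2K}\,\mathbb E_\tau\sum_\rho\mathbb E_{s\sim\mathcal B_p}\big|Z_\rho-Z/M\big| . \tag{5}$$

Fix a light pair $(\tau,\rho)$, and let
$$\mathcal H=\{x:\ r(x,\tau)=\rho\text{ and }Q(x,\tau)>1/(64\varepsilon)\},\qquad\Xi=\sum_{x\in s\cap\mathcal H}Q(x,\tau).$$
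Then $\mathbb E\,\Xi=K\Pr[X\in\mathcal H\mid\tau]\le2K/M$, and therefore $p|\mathcal H|\le64\varepsilon\,\mathbb E\,\Xi\le128\varepsilon K/M$.

Once $s\setminus\mathcal H$ is fixed, $Z_\rho-Z/M$ equals $(1-1/M)\Xi$ minus a constant, and $1-1/M\ge1/2$. By Claim 5.2,
$$\mathbb E_s|Z_\rho-Z/M|\ \ge\ \frac{K\Pr[X\in\mathcal H\mid\tau]}{4\sqrt2\,\sqrt{1+128\varepsilon K/M}} .$$
Summing over the light pairs in (5) and using Lemma 5.1, we obtain
$$\varepsilon\ \ge\ \frac{3/4-2\varepsilon}{8\sqrt2\,\sqrt{1+128\varepsilon K/M}}\ \ge\ \frac1{16\sqrt{1+128\varepsilon K/M}} .$$
Since $1/(256\varepsilon^2)\ge16$, this implies $128\varepsilon K/M\ge1/(512\varepsilon^2)$. That is, $K/M\ge2^{-16}\varepsilon^{-3}$. ∎

## 6 Proof of Theorem 3

We treat two rounds first, and then extend the construction to three. In both cases put
$$t=\lceil\log(1/\varepsilon)\rceil+5,\qquad\eta=2^{-t}\le\varepsilon/32,\qquad m=k-3t .$$
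With these values, the bound of Lemma 3.1 equals $\eta$.

A prime on a message denotes the value that Eve delivers. Messages of the wrong length are padded or truncated. We may assume that Eve is deterministic, by including her coins in $E$, and that she sees Alice's first message before acting. We may also assume that she eventually delivers something at every step, since the effect of withholding a message can be reproduced afterwards from her view. The last delivery of the protocol triggers no reply, so we may assume that it takes place at the very end.

Both protocols below are correct, run in polynomial time and send $O(k+\log n)$ bits. It remains to prove robustness and extraction.

### 6.1 Proof of Theorem 3 for two rounds

Let $\mathsf{nmExt}$ be the $(k-t,\eta)$-non-malleable extractor of Theorem 2.2(1). We parse its truncated output as $(\kappa,\pi)$, where $\pi\in\{0,1\}^t$ and $\kappa$ is a short-hash key for inputs of length $O(k+\log n)$. This takes $O(t+\log k+\log\log n)$ bits, which are available when $C$ is large enough.

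1. Alice sends a uniform seed $Y$ and sets $(\kappa,\pi)=\mathsf{nmExt}(X,Y)$.
2. Bob sets $(\kappa',\pi')=\mathsf{nmExt}(X,Y')$. He draws a source-hash key $Z$ and an element $W\in\mathbb F$, and sends $Z$, $W$ and
$$T=h_{\kappa'}(Z,W^3)\oplus\pi'.$$
He outputs $R_B=[W\cdot H_Z(X)]_m$.

Alice accepts if $T'=h_\kappa(Z',W'^3)\oplus\pi$, and then outputs $[W'\cdot H_{Z'}(X)]_m$.

Let $\mathcal G$ be the event that Eve changes nothing. On $\mathcal G$ we have $R_A=R_B$. The following claim is the argument of [DW09].

**Claim 6.1.** *Alice accepts outside $\mathcal G$ with probability at most $4\eta$.*

*Proof.* At a cost of $\eta$, fix a value of $E$ given which $X$ has min-entropy at least $k-t$. Now $Y'$ is a function of $Y$. Let $f(Y)=Y'$ when $Y'\ne Y$, and let $f(Y)$ be some other seed when $Y'=Y$. The event in question is determined by $(\kappa,\pi)$, $\mathsf{nmExt}(X,f(Y))$, $Y$ and Bob's coins. At a further cost of $\eta$, we may take $(\kappa,\pi)$ to be uniform and independent of the rest.

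If $Y'\neq Y$, then Eve's message is independent of $\pi$, and Alice accepts with probability $\eta$. If $Y'=Y$, then $T$ is independent of $\kappa$. In this case, changing $T$ alone causes rejection. If Eve changes $(Z,W)$, then acceptance requires $h_\kappa$ to map a nonzero vector to $T\oplus T'$, where both the vector and the target are independent of $\kappa$. This has probability at most $2\eta$. ∎

Robustness follows. For extraction, apply Lemma 3.1 with $V=(E,Y,Z)$, $A=H_Z(X)$, $\Psi(u)=h_{\kappa'}(Z,u)\oplus\pi'$ and constant $\Lambda$. Its hypothesis holds by (3), so Bob's key has bias at most $\eta$.

The event $\mathcal G$ is determined by Eve's view. Hence the variable that equals $R_B$ on $\mathcal G$ and $\bot$ elsewhere also has bias at most $\eta$. It differs from $R_A$ with probability at most $4\eta$, so Alice's key has bias at most $9\eta\le\varepsilon$. ∎

### 6.2 Proof of Theorem 3 for three rounds

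Let $\ell=\lfloor k/4\rfloor$. For $a\in\{0,1\}^k$, write $a^\circ=[a]_\ell$. Let $G$ be as in Lemma 3.2, with output parsed as $(\kappa,\pi)$, where $\pi\in\{0,1\}^t$ and $\kappa$ is a short-hash key for inputs of length $O(k)$. The output length is $\mu=O(t+\log k)$. When $C$ is large enough,
$$k\ge\ell+5t\qquad\text{and}\qquad\xi:=2^{2\mu+4t+1-\beta\ell}\le\eta^2 .$$

1. Alice sends a source-hash key $Y$ and sets $a_A=H_Y(X)$.
2. Bob sends a source-hash key $Z$ and a short-hash key $\Gamma$ for $k$-bit inputs. He sets
$$a_B=H_{Y'}(X),\qquad b_B=[H_Z(X)]_t,\qquad c_B=h_\Gamma(a_B).$$
3. Alice sets $b_A=[H_{Z'}(X)]_t$ and $c_A=h_{\Gamma'}(a_A)$. She draws $U\in\{0,1\}^\ell$ and $W\in\mathbb F$, and sets $(\kappa,\pi)=G(a_A^\circ,U)$. She sends $U$, $W$ and
$$T=h_\kappa(W^3,\Gamma',c_A)\oplus\pi\oplus b_A,$$
and outputs $R_A=[Wa_A]_m$.

Bob sets $(\kappa',\pi')=G(a_B^\circ,U')$. He accepts if
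$$T'=h_{\kappa'}(W'^3,\Gamma,c_B)\oplus\pi'\oplus b_B, \tag{6}$$
and then outputs $[W'a_B]_m$.

After seeing $(E,Y)$, Eve decides whether step 2 or step 3 comes first. Each error of such an adversary is at most the sum of the corresponding errors of two adversaries who always use one order. We bound these by $2\eta$ and $21\eta$, for a total of $23\eta\le\varepsilon$.

**Alice finishes first.** Here $(Z',\Gamma')$ is a function of $(E,Y)$, and $Y'$ is a function of $(E,Y,U,W,T)$. Lemma 3.1, with $V=(E,Y,U)$, $A=a_A$ and constant $\Lambda$, shows that $R_A$ has bias at most $\eta$. Bob's later message is independent of everything involved.

Given $(E,Y,U,W,T,\Gamma,a_B^\circ,c_B)$, the secret has average min-entropy at least $k-\ell-2t\ge3t$, and $Z$ is independent of the secret and of these variables. By (2), $b_B$ is $\eta$-close to uniform given these variables and $Z$. All other terms of (6) are determined by them, so Bob accepts with probability at most $2\eta$. This bounds both the robustness error and the bias of $R_B$.

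**Bob moves first.** Now $Y'$ is a function of $(E,Y)$, and $(Z',\Gamma')$ is a function of $V_0=(E,Y,Z,\Gamma)$. Let $L=(b_A,b_B,c_A,c_B)$, a string of $4t$ bits. The pair $(U,W)$ is independent of $(V_0,a_A,a_B,L)$. By (2):

- (i) $a_A^\circ$ is $\eta$-close to uniform given $V_0$;
- (ii) $b_B$ is $\eta$-close to uniform given $(V_0,a_B^\circ,c_B)$, because $Z$ is independent of $(X,E,Y,\Gamma,a_B^\circ,c_B)$.

Let $\mathcal G$ be the event that
$$(U',W',\Gamma')=(U,W,\Gamma),\qquad a_A=a_B,\qquad b_A\oplus b_B=T\oplus T'.$$
On $\mathcal G$, Bob accepts and $R_B=R_A$.

**Claim 6.2.** *Bob accepts outside $\mathcal G$ with probability at most $10\eta$.*

*Proof.* If Bob accepts outside $\mathcal G$, then one of the following events occurs.

- $\mathcal F_1$: Bob accepts and $(a_B^\circ,U')\ne(a_A^\circ,U)$.
- $\mathcal F_2$: Bob accepts, $(a_B^\circ,U')=(a_A^\circ,U)$, and $(W',\Gamma,c_B)\neq(W,\Gamma',c_A)$.
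- $\mathcal F_3$: $a_A\ne a_B$ and $h_\Gamma(a_A)=h_\Gamma(a_B)$.

Indeed, if he accepts and none of them occurs, then $(U',W',\Gamma')=(U,W,\Gamma)$ and $a_A=a_B$, and (6) reduces to $b_A\oplus b_B=T\oplus T'$.

Since $\Gamma$ is independent of $(a_A,a_B)$, we have $\Pr[\mathcal F_3]\le2\eta$.

The other two events are determined by $(V_0,a_A^\circ,a_B^\circ,L)$ and $(U,W)$. By (i), at a cost of $\eta$ we may change the law of the former tuple so that $a_A^\circ$ is exactly uniform given $V_0$. We work with the changed law from now on. By (ii), any function of $(V_0,a_B^\circ,c_B,U,W)$ now equals $b_B$ with probability at most $3\eta$.

*The event $\mathcal F_1$.* For each $v\in\{0,1\}^t$, let $(U'_v,W'_v,T'_v)$ be the message that Eve would deliver on seeing the tag $v$. It is a function of $(V_0,U,W)$. Let $\mathcal E_v$ be the event that this message satisfies (6). Solving (6) for $b_B$ shows that $\Pr[\mathcal E_v]\le3\eta$.

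For fixed $V_0$ and $W$, the event "$T=v$ and $\mathcal E_v$" is a predicate of $G(a_A^\circ,U)$, $G(a_B^\circ,U'_v)$, $L$ and $U$. If the first of these is replaced by a fresh uniform string, then $T$ becomes uniform and independent of $\mathcal E_v$. So Lemma 3.2, averaged over $V_0$ and $W$, gives
$$\Pr[\mathcal F_1\text{ and }T=v]\le2^{-t}\cdot3\eta+\xi .$$
Summing over $v$ yields $\Pr[\mathcal F_1]\le3\eta+2^t\xi\le4\eta$.

*The event $\mathcal F_2$.* Let $z=(W^3,\Gamma',c_A)\oplus(W'^3,\Gamma,c_B)$. Since cubing is injective, $\mathcal F_2$ implies
$$z\neq0\qquad\text{and}\qquad h_\kappa(z)=T\oplus T'\oplus b_A\oplus b_B. \tag{7}$$
For fixed $V_0$ and $W$, condition (7) is a predicate of $G(a_A^\circ,U)$, $L$ and $U$. Apply Lemma 3.2 with $A'$ equal to the bitwise complement of $a_A^\circ$, so that its tampering condition always holds. At a cost of $\xi$, we may then take $(\kappa,\pi)$ to be fresh and uniform.

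Now $\kappa$ is independent of $(V_0,U,W,L,T)$, and this tuple determines both $z$ and the right-hand side of (7). Hence $\Pr[\mathcal F_2]\le2\eta+\xi\le3\eta$.

The total is at most $2\eta+\eta+4\eta+3\eta=10\eta$. ∎

Robustness follows from Claim 6.2. For extraction, we apply Lemma 3.1 with
$$V=(V_0,U),\qquad A=a_A,\qquad\Psi(u)=h_\kappa(u,\Gamma',c_A)\oplus\pi\oplus b_A .$$
Its hypothesis holds by (3), and Eve's view is determined by $(V,W,T)$. Taking $\Lambda$ constant shows that $R_A$ has bias at most $\eta$.

For Bob, let $\Lambda=b_A\oplus b_B$ if $a_A=a_B$, and let $\Lambda$ be a special symbol otherwise. Let $\sigma(V,W,T)=T\oplus T'$ if $(U',W',\Gamma')=(U,W,\Gamma)$, and let it be a value that $\Lambda$ never takes otherwise. Then $\{\Lambda=\sigma\}$ is exactly $\mathcal G$. So the variable that equals $R_A$ on $\mathcal G$ and $\bot$ elsewhere has bias at most $\eta$. By Claim 6.2, it differs from $R_B$ with probability at most $10\eta$. Thus $R_B$ has bias at most $21\eta$, and Theorem 3 follows. ∎
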